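\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{booktabs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fut}{\operatorname{Fut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
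\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}

\title{A corrected form of the Cheltsov--Rubinstein conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition, in every dimension, for an asymptotically log Fano pair to admit K\"ahler--Einstein edge metrics with small rational cone angles. The base of the associated log Calabi--Yau fibration must be K-semistable, and certain intersection numbers, attached to the divisors along which it fails to be K-stable, must have the right sign.
\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler--Einstein edge (KEE) metric on a pair $(X,D)$ is a K\"ahler--Einstein metric on $X\setminus D$ with cone angle $2\pi\beta$ along $D$. Cheltsov--Rubinstein \cite{CR15} asked which pairs carry such metrics, with positive Ricci curvature, when $\beta$ is small. The candidates are the following.

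\begin{definition}[\cite{CR15}]
Let $D$ be a prime divisor on a normal projective variety $X$ over $\bC$. The pair $(X,D)$ is asymptotically log Fano if $(X,(1-\beta)D)$ is log Fano for all small $\beta>0$.
\end{definition}

\begin{conjecture}[\cite{CR15}]\label{conj}
If moreover $X$ and $D$ are smooth and $n=\dim X$, then KEE metrics with small cone angle exist exactly when $(K_X+D)^n=0$.
\end{conjecture}

The condition is necessary by Fujita \cite{F16}. Fujita--Liu--S\"u{\ss}--Zhang--Zhuang \cite{FLSZZ} showed that it is not sufficient. They also found a second necessary condition. Let $\phi\colon X\to Y$ be the ample model of $-(K_X+D)$, and write $K_X+D\sim_\bQ\phi^*(K_Y+B+M)$ by the canonical bundle formula. Then the base $(Y,B+M)$ must be K-semistable. Their surfaces show that the two conditions together still do not suffice.

In dimension $2$ the problem has been settled case by case \cite{CR15,CRZ,FLSZZ,F19b}; see \cite{Jin} for several boundary components. Hattori \cite{H1} computed adiabatic limits of $\delta$-invariants over curves, but such a limit does not decide the question when it equals $1$. Liu--Zhou \cite{LZ} proved that K-polystability changes only finitely often with $\beta$ as long as the volume is bounded below. Here the volume tends to zero.

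In this note we find the missing condition. Put $d=\dim Y$ and $r=n-d$, and suppose that the base is K-semistable. Let $w$ be a divisorial valuation on $Y$ with $A_{Y,B+M}(w)=S_{Y,B+M}(w)$. After scaling $w$, the fibers of $\phi$ have a \emph{K-semistable reduction} along $w$ (Definition \ref{def:red}). We show that each such reduction extends to a test configuration $(\cX,\cD)$ of $(X,D)$. On its compactification over $\bP^1$ we set
\[
c_j=-\big(-K_{\overline\cX/\bP^1}-\overline\cD\big)^{d+1-j}\cdot\overline\cD^{\,r+j},\qquad c=(c_1,\dots,c_{d+1}).
\]
We write $c>0$ if the first nonzero entry is positive.

\begin{theorem}\label{thm:main}
Let $(X,D)$ be as in Conjecture \ref{conj}. There is $\beta_0>0$ such that, for each rational $\beta\in(0,\beta_0)$, the pair $(X,(1-\beta)D)$ admits a KEE metric if and only if
\begin{enumerate}
\item $(K_X+D)^n=0$;
\item $(Y,B+M)$ is K-semistable;
\item for every K-semistable reduction along a divisorial valuation $w$ with $A_{Y,B+M}(w)=S_{Y,B+M}(w)$, either $c>0$, or $c=0$ and $(\cX,\cD)$ is a product.
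\end{enumerate}
\end{theorem}

The number $c_1$ depends only on $w$. If one reduction along $w$ is K-stable, then there is no other (Proposition \ref{prop:red}). Theorem \ref{thm:general} extends the criterion to singular pairs and to several boundary components with cone angles in a fixed rational ratio. Throughout, $\beta$ is rational, as in the results on K-stability that we quote. We do not treat irrational angles.

Over a curve, $c_1$ has a simple form.

\begin{corollary}\label{cor:curve}
Suppose that $Y=\bP^1$ and put $\ell=-\deg(K_Y+B+M)$. Assume that $\lct(X,D;\phi^*p)\geq\ell/2$ for all $p\in Y$, which is condition (2). At a point $p$ where equality holds, make a base change of some degree $e$, totally ramified at $p$, and replace the fiber over $p$ by a K-semistable one. Call the result $(X',D')$. Then KEE metrics with small cone angle exist if $2D'^n<eD^n$ at every such point, and do not exist if $2D'^n>eD^n$ at one of them.
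\end{corollary}

In Section \ref{sec:ex} we apply the theorem to three smooth threefolds with the same $D$, the same base and the same general fiber. Only one has KEE metrics with small cone angle, and for another the obstruction appears only in the last coefficient $c_{d+1}$.

The signs of successive terms in an adiabatic expansion of the Futaki invariant were used to define stability of fibrations, over a fixed base, by Dervan--Sektnan \cite{DS} and Hattori \cite{H2}. The main point here is sufficiency. A destabilizing divisor may depend on $\beta$, and we control this dependence in Section \ref{sec:opt}. There we use bounded complements as in \cite{BLX} and multi-parameter degenerations as in \cite{XZ25}.

\section{Degenerations of asymptotically log Fano pairs}

\subsection{Preliminaries}

As usual, $A$, $S$ and $T$ denote the log discrepancy, the expected vanishing order and the pseudo-effective threshold, and $\delta=\inf A/S$, $\alpha=\inf A/T$. In dimension $n$ one has $T/(n+1)\le S\le T$ \cite{BJ}. A \emph{complement} on $X$ is a $\bQ$-divisor $\Theta\geq0$ such that $(X,\Theta)$ is lc and $K_X+\Theta\sim_\bQ0$. We use the following results, in which $(X,\Lambda)$ is a log Fano pair of dimension $n$.

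\smallskip
\noindent\textbf{(P1)} The pair is K-semistable if and only if $\delta\geq1$ \cite{F19a,BJ}. It is K-polystable if and only if, in addition, every special test configuration with $\Fut=0$ is a product \cite{LX}. This is equivalent to the existence of a K\"ahler--Einstein metric \cite{LXZ}, which is an edge metric if $X$ and the support of $\Lambda$ are smooth \cite{JMR,GP}.

\smallskip
\noindent\textbf{(P2)} A test configuration with integral central fiber $X_0$ is determined by $v=\ord_{X_0}|_{\bC(X)}$, and \cite{F19a,BLZ}
\[
\Fut=A(v)-S(v)=-\frac{(-K_{\overline\cX/\bP^1}-\Lambda_{\overline\cX})^{n+1}}{(n+1)(-K_X-\Lambda)^n}.
\]

\smallskip
\noindent\textbf{(P3)} If $\delta\le1$, then $\delta$ is computed by a prime divisor $E$ over $X$ \cite[Theorem 1.2]{LXZ}. Any such $E$ induces a special test configuration whose central fiber has the same $\delta$ \cite[Theorem 1.1]{BLZ}. For $0<a<\delta/(n+1)$ and $0\le G\sim_\bQ-K_X-\Lambda$, the divisor $E$ is an lc place of a complement $\Theta\ge\Lambda+aG$ \cite[Lemma 3.1]{LXZ}.

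\smallskip
\noindent\textbf{(P4)} Let $\Delta$ be a reduced divisor on $X$, and let $G\geq0$ with $qG$ integral. There is $N=N(n,q)$ with the following property. If a complement $\Theta\geq(1-\frac1{2N})\Delta+G$ satisfies $A_{X,\Theta}(E)\le\frac1{2N}$, then $E$ is an lc place of a complement $\Theta'\geq\Delta+G$ with $N(K_X+\Theta')\sim0$. This is \cite[Theorem 1.7]{Bir}, applied after extracting $E$ and running an anti-log-canonical MMP, as in \cite[Theorem 3.5]{BLX}.

\smallskip
\noindent\textbf{(P5)} If a log Fano pair over a field of characteristic zero is geometrically K-unstable, then some geometrically irreducible lc place of a complement $\Theta\geq\Lambda$ has $A<S$ \cite[Theorem 1.2]{Z}.

\smallskip
\noindent\textbf{(P6)} K-semistable log Fano pairs with fixed numerical invariants form a stack with a proper good moduli space, to which the CM $\bQ$-line bundle descends \cite{LXZ,XZ20}. A K-stable limit of a one-parameter family is its only K-semistable filling \cite[Theorem 1.1]{BX}.

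\subsection{Basic setup and notation}

A \emph{triple} $(X,\Delta,D)$ consists of a normal projective variety $X$ of dimension $n$, a reduced divisor $\Delta\neq0$, and an effective $\bQ$-Cartier integral divisor $D$ with support $\Delta$. We require that, for some rational $\gamma>0$, the pair $(X,\Delta_\beta)$ with $\Delta_\beta:=\Delta-\beta D$ is log Fano for $0<\beta\leq\gamma$. The introduction concerns the case $\Delta=D$. Put
\[
L:=-K_X-\Delta,\qquad L_\beta:=L+\beta D.
\]
Then $(X,\Delta)$ is lc and $L$ is semi-ample. Let $\phi\colon X\to Y$ be the ample model of $L$, with $L\sim_\bQ\phi^*L_Y$, and put $K=\bC(Y)$, $d=\dim Y$ and $r=n-d$.

We write $A_\beta,S_\beta,T_\beta,\delta_\beta$ for the invariants of $(X,\Delta_\beta)$. We also put $A_0=A_{X,\Delta}$, and let $S_0(v),T_0(v)$ be the invariants of $v|_K$ with respect to $L_Y$. They vanish if $v|_K$ is trivial. By the definition of the discriminant,
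\[
A_{Y,B+M}(w)=\min\{A_0(v)\mid v\text{ divisorial},\ v|_K=w\}.
\]
So the base is K-semistable if and only if $A_0\geq S_0$. This forces $r\geq1$, as one sees from a component of $\Delta$.

Let $F$ be the generic fiber of $\phi$. We call $F$ K-semistable (or K-stable) if $(F,\Delta_\beta|_F)$ is geometrically so for small $\beta$. On $F$ we have
\begin{equation}\label{eq:fiber}
A(v)-S(v)=A_0(v)+\beta\big(v(D)-S(D|_F;v)\big).
\end{equation}
Hence either property persists when $\beta$ decreases.

A \emph{degeneration} of the triple is a normal test configuration $\cX\to\bA^1_\lambda$ with integral central fiber $X_0$ such that $\cL:=-K_\cX-\Delta_\cX$ is semi-ample and $\cL_\beta:=\cL+\beta\cD$ is ample for small $\beta$. Here $\Delta_\cX$ and $\cD$ are the closures of $\Delta\times\bG_m$ and $D\times\bG_m$. The degeneration is \emph{special} if it is a special test configuration of $(X,\Delta_\beta)$ for small $\beta$. Its central fiber is then again a triple.

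Let $\psi\colon\cX\to\cY$ be the ample model of $\cL$, and put $\overline\cL=-K_{\overline\cX/\bP^1}-\Delta_{\overline\cX}$. Since $\dim\cY=d+1$, (P2) gives
\begin{equation}\label{eq:fut}
A_\beta(v)-S_\beta(v)=\frac{\sum_{j=0}^{d+1}\binom{n+1}{r+j}c_j\beta^{r+j}}{(n+1)L_\beta^n},
\qquad c_j:=-\overline\cL^{\,d+1-j}\cdot\overline\cD^{\,r+j}.
\end{equation}

The next construction is a version of one in \cite{XZ25}. Let $E_1,\dots,E_k$ be prime divisors over $X$, and let $\bT\subset\bA^k$ be the torus. Define divisors $\cE_j$ over $X\times\bA^k$ by
\[
\ord_{\cE_j}\Big(\sum_{u\in\bZ^k} f_ut^u\Big)=\min_u\big(\ord_{E_j}f_u+u_j\big).
\]

\begin{lemma}\label{lem:family}
Suppose that all $E_j$ are lc places of one complement $\Theta\geq\Delta$. Then $X\times\bT$ extends to a normal projective $\bT$-equivariant family $\cX\to\bA^k$ with $\operatorname{div}(t_j)=\cE_j$, on which $\cL$ is semi-ample and $\cL_\beta$ is ample for small $\beta$. For every such $\Theta$ the pair $(\cX,\Theta_\cX+\cE)$ is lc, where $\cE=\sum\cE_j$. The family is flat with reduced $S_2$ fibers, so its pullback by any monomial map $\bA^l\to\bA^k$ is normal.
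\end{lemma}

\begin{proof}
The $\cE_j$ are lc places of the log Calabi--Yau pair
\[
\big(X\times\bA^k,\ \Theta\times\bA^k+\operatorname{div}(t_1\cdots t_k)\big).
\]
By \cite{BCHM} we can extract exactly these divisors on a $\bQ$-factorial model of Fano type over $\bA^k$. On it, $\operatorname{div}(t_j)=\cE_j+X_j'$. The MMP for $\sum X_j'$ over $\bA^k$ contracts exactly the $X'_j$. Let $\cX$ be the ample model of $\cL_\beta$ on the result. It is independent of $\beta$ for small $\beta$, by finiteness of models. This last step contracts no divisor, because $L_\beta$ is ample and $\cE_j$ is the only divisor over $\{t_j=0\}$. On $\cX$ the divisor $\cL$ is nef, hence semi-ample.

The pair $(\cX,\Theta_\cX+\cE)$ is crepant to the pair above, so it is lc. Adjunction to the Cartier divisors $\cE_j$, one at a time, shows that the family is flat with slc fibers (see \cite[Theorem 4.54]{K23}).
\end{proof}

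In particular, every divisorial lc place of a complement $\Theta\geq\Delta$ comes from a degeneration.

\subsection{Two estimates}

\begin{lemma}\label{lem:limit}
The following hold as $\beta\to0$.
\begin{enumerate}
\item $\liminf S_\beta(v)\geq S_0(v)$ for every divisorial $v$.
\item If $v$ comes from a degeneration, then $S_\beta(v)\to S_0(v)$. If moreover $v|_K$ is trivial, then $S_\beta(v)/\beta\to S(D|_F;v)$.
\item If $\limsup\delta_\beta\geq1$, then the base and the generic fiber are K-semistable.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V=(D|_F)^r$, so that $L_\beta^n\sim\binom nr L_Y^dV\beta^r$.

(1) This is the argument of \cite[Section 3.2]{FLSZZ}. For $x<T_0(v)$, Fujita approximation gives an ample $H$ on a model of $Y$ such that $H^d$ is close to $\vol(L_Y-xv)$ and $L_Y-H$ is equivalent to an effective divisor of value at least $x$. With $s=\beta/\gamma$,
\[
\vol\big(L_\beta-(1-s)xv\big)\geq\big((1-s)H+sL_\gamma\big)^n\geq\tbinom nr(1-s)^dH^dV\beta^r.
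\]
Now apply Fatou's lemma.

(2) Put $\cL'=\overline\cL+A_0(v)X_0$ and $\cD'=\overline\cD+v(D)X_0$. By (P2),
\[
(n+1)L_\beta^n\,S_\beta(v)=(\cL'+\beta\cD')^{n+1}.
\]
The class $\cL'$ is pulled back from the test configuration $\overline\cY$ of $(Y,L_Y)$ defined by $v|_K$, on which its degree is $(d+1)L_Y^dS_0(v)$. The coefficient of $\beta^r$ gives the first limit. If $v|_K$ is trivial, then $\overline\cY=Y\times\bP^1$. Over the generic point of $Y$, the pair $(\overline\cX,\cD')$ is then the test configuration of $(F,D|_F)$ defined by $v$, of degree $(r+1)VS(D|_F;v)$. The coefficient of $\beta^{r+1}$ gives the second limit.

(3) For the base, use (1). Suppose that $F$ is K-unstable for all small $\beta$. By (P5) and (P4), a destabilizing divisor $E$ is an lc place of a complement of the geometric generic fiber that contains $\Delta|_F$. That complement equals $\Delta|_F$. So $A_0(E)=0$ and $\ord_E(D)<S(D|_F;E)$. As $L$ is semi-ample, $E$ is an lc place of a complement $\Theta\ge\Delta$ on $X$. By (2), $\lim A_\beta(E)/S_\beta(E)<1$, a contradiction.
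\end{proof}

\begin{lemma}\label{lem:lower}
If the base is K-semistable, then $\inf_{0<\beta\leq\gamma}\delta_\beta>0$.
\end{lemma}

\begin{proof}
Below, $C$ denotes constants that depend only on the triple and on the following choices. Take a finite map $Y\to\bP^d$ given by sections of a multiple of $L_Y$. Extend it to a generically finite morphism $\pi\colon Z\to \Pi:=\bP^d\times\bP^r$, where $\mu\colon Z\to X$ is a resolution.

Let $0\le G\sim_\bQ L_\beta$ and put $G'=\pi_*\mu^*G$. Since $\mu^*G$ is nef, the negativity lemma gives $\mu^*G\leq\pi^*G'$. Since $L^{d+1}\equiv0$, the bidegree $(a_1,a_2)$ of $G'$ satisfies $a_1\leq C$ and $a_2\leq C\beta$.

Let $v$ be divisorial. If $v$ is nontrivial on $\bP^d$, pass to a smooth model of $\bP^d$ on which its center is a divisor. Over the generic point of the center, write the pullback of $G'$ as $G_1+G_2$, where $G_1$ is vertical and $G_2$ does not contain the fiber. The coefficients of the equation of $G'$ are forms of degree $a_1$ on $\bP^d$, so $v(G_1)\leq CT_0(v)$. The divisor $G_2$ has multiplicity at most $a_2$ at every point of the fiber, so $v(G_2)\leq a_2A_\Pi(v)$. Also $A_\Pi(v)=A_Z(v)+v(K_{Z/\Pi})\leq CA_\gamma(v)$, because $(X,\Delta_\gamma)$ is klt. Thus
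\[
T_\beta(v)\leq C\big(T_0(v)+\beta A_\gamma(v)\big).
\]
Finally, $T_0\leq(d+1)A_0\le(d+1)A_\beta$ and $\beta A_\gamma\leq\gamma A_\beta$.
\end{proof}

\section{Optimal degenerations for small angles}\label{sec:opt}

The aim of this section is the following result.

\begin{proposition}\label{prop:compact}
Suppose that the base is K-semistable. Let $\beta_i\to0$, and let $v_i$ be the valuation of a prime divisor computing $\delta_{\beta_i}\leq1$. After passing to a subsequence, there are prime divisors $E_1,\dots,E_k$ over $X$, positive integers $n_{ij}$ and $\beta_*>0$ such that
\[
A_\beta(v_i)=\sum_jn_{ij}A_\beta(E_j),\qquad S_\beta(v_i)=\sum_jn_{ij}S_\beta(E_j)
\]
for all $i$ and all $0<\beta\le\beta_*$. Moreover, all $v_i$ and all $E_j$ come from special degenerations.
\end{proposition}

By Lemma \ref{lem:lower} we can fix a rational number $\alpha$ with $0<\alpha<\delta_{\beta_i}/(n+1)$ for all $i$. We will construct one family as in Lemma \ref{lem:family} whose central fiber has a component carrying nearly all the volume. The next lemma then shows that there is no other component.

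\subsection{A rigidity lemma}

\begin{lemma}\label{lem:rigid}
Let $\cX$ be a special test configuration of a log Fano pair $(X,\Lambda)$, whose central fiber $(X_0,\Lambda_0)$ has $\alpha$-invariant at least $\alpha$. Let $\cX'$ be a normal test configuration with reduced central fiber and with $\cM=-K_{\cX'}-\Lambda_{\cX'}$ ample. Suppose that the birational transform of $X_0$ is a component $W$ of $X_0'$, and that
\[
\cM^n\cdot W>(1-\alpha^n)(-K_X-\Lambda)^n.
\]
Then $\cX'=\cX$.
\end{lemma}

\begin{proof}
Put $M_0=-K_{X_0}-\Lambda_0$. Pushing sections of $m\cM$ forward to $\cX$ and restricting them gives a finitely generated linear series $J_m\subset H^0(X_0,mM_0)$ of volume $\cM^n\cdot W$. Fix $m\geq2$ with $J_{jm}=J_m^j$ for all $j$.

Suppose that $(X_0,\Lambda_0+\frac1m|J_m|)$ is not klt. Then some divisor $E$ over $X_0$ has $\ord_E(J_m)\geq mA(E)\geq m\alpha T(E)$. Hence
\[
\cM^n\cdot W\leq\vol\big(M_0-\alpha T(E)E\big)\leq(1-\alpha^n)M_0^n,
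\]
contrary to the assumption. For the second inequality, take an Okounkov body of $M_0$ with first coordinate $\ord_E$. Its part where $\ord_E\leq\alpha T(E)$ contains a copy of the whole body scaled by $\alpha$.

So a general $\Gamma'\in\frac1m|m\cM|$ has a transform $\Gamma$ for which $(\cX,\Lambda_\cX+\Gamma+X_0)$ is plt near $X_0$, by inversion of adjunction. This pair is crepant to the log Calabi--Yau pair $(\cX',\Lambda_{\cX'}+\Gamma'+X'_0)$. Thus each component of $X_0'$ is an lc place of it, and $X_0'=W$. Now use (P2).
\end{proof}

\subsection{The limit valuation}

Fix a non-principal ultrafilter on the indices $i$. The words ``almost all'' refer to it. Let $\Bbbk$ be the corresponding ultrapower of $\bC$, an algebraically closed field. A sequence of points on a complex variety defines a $\Bbbk$-point. Conversely, finitely many varieties, divisors and maps over $\Bbbk$ are defined over a finitely generated $\bC$-subalgebra $\cO(U)\subset\Bbbk$. This inclusion gives a sequence of points of $U$, and every dense open subset of $U$ contains almost all of them. We call the fibers over these points the \emph{specializations}. Any property that spreads out from the generic point of $U$ holds for almost all specializations.

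\begin{lemma}\label{lem:ultra}
For $0\le G\sim_\bQ L$ on $X_\Bbbk$, there is a complement $\Theta\geq\Delta+\frac\alpha2G$ on $X_\Bbbk$ such that $v_i$ is an lc place of the specialization $\Theta_i$ for almost all $i$.
\end{lemma}

\begin{proof}
For large $i$ the class $L_{\beta_i}-\frac12L$ is ample. By (P3) and (P4), for almost all $i$ the valuation $v_i$ is an lc place of a complement $\Theta_i\geq\Delta+\frac\alpha2G_i$ with $N(\Theta_i-\Delta)\in|NL|$, where $N$ is fixed. This sequence of points of $|NL|$ defines $\Theta$. Specializing a log resolution shows that $(X_\Bbbk,\Theta)$ is lc.
\end{proof}

Until the end of Subsection \ref{sub:main} we work over $\Bbbk$, so now $K=\Bbbk(Y)$. Fix one complement $\Theta$ as in the lemma. On a log resolution there is a stratum, with generic point $\zeta$ and local equations $x_1,\dots,x_k$, such that almost all $v_i$ are monomial at its specialization, with weights $\xi_i\in\bZ_{>0}^k$. Choose the resolution with $k$ minimal.

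For $u\in\bZ^k$, write $u\succ0$ if $\langle\xi_i,u\rangle>0$ for almost all $i$. This is a total order. Otherwise almost all $\xi_i$ would lie in a rational hyperplane, and a toroidal blow-up would decrease $k$. If $f$ is regular at $\zeta$, let $f_ux^u$ be the $\succ$-least term of its expansion, and put
\[
\nu(f)=u,\qquad\bar f=f_uz^u\in\kappa:=\Bbbk(\zeta)(z_1,\dots,z_k).
\]
Both definitions extend multiplicatively to $\Bbbk(X)^*$.

Let $\kappa_0\subset\kappa$ be the field generated by the $\bar f$ with $f\in K^*$. Functions whose initial forms are linearly (or algebraically) independent over $\kappa_0$ are so over $K$, and the same holds over $\Bbbk$. Thus $\operatorname{trdeg}\kappa/\kappa_0\leq r$ and $\operatorname{trdeg}\kappa_0/\Bbbk\leq d$. Both are equalities, since $\operatorname{trdeg}\kappa/\Bbbk=n$.

Call a regular $k$-dimensional cone $\tau\subset\mathbb R^k_{\geq0}$ \emph{admissible} if its interior contains almost all $\xi_i$. Every regular subdivision of the orthant contains an admissible cone, so any two admissible cones contain a third. We say that a statement holds \emph{for small $\tau$} if it holds for all admissible subcones of some admissible cone.

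The primitive generators $\rho_j$ of $\tau$ define lc places $E_j$ of $(X,\Theta)$. On a toroidal blow-up they meet transversally at a point $\zeta_\tau$ over $\zeta$. We call $f$ \emph{$\tau$-monomial} if $f/x^{\nu(f)}$ is a unit at $\zeta_\tau$. A power series has only finitely many minimal exponents, so each $f$ is $\tau$-monomial for small $\tau$.

Lemma \ref{lem:family} gives a family
\[
\cX_\tau\longrightarrow\bA^k_\tau:=\Spec\Bbbk[t^u\mid u\in\tau^\vee\cap\bZ^k],
\]
with fiber $X_0$ over the origin. Here $t_j=t^{u_j}$ for the basis $(u_j)$ dual to $(\rho_j)$. Adjoin the $t_j$ and the $x^{u_j}/t_j$ to the local ring of $\zeta_\tau$, and localize at $(t_1,\dots,t_k)$. The result is a regular local ring $\cO_\tau$ with parameters $t_j$, which define the divisors $\cE_j$. Its residue field is $\kappa$. If $f$ is $\tau$-monomial, then $ft^{-\nu(f)}$ is a unit of $\cO_\tau$ with residue $\bar f$.

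\subsection{The main component}\label{sub:main}

Choose effective Cartier divisors $P=\phi^*P_Y$ and $H$ that are equivalent to positive multiples of $L$ and $L_\gamma$ and do not contain the image of $\zeta$. Put
\[
R_{a,b}=H^0(X,aP+bH)\subset\Bbbk(X),
\]
and let $\bar R_{a,b}\subset\kappa$ be the span of the initial forms. Then $\dim\bar R_{a,b}=\dim R_{a,b}$. Let $\cP$ and $\cH$ be the closures of $P\times\bT$ and $H\times\bT$ in $\cX_\tau$. They are $\bQ$-linearly equivalent to multiples of $\cL$ and $\cL_\gamma$. Let $\psi$ be the morphism defined by $\cL$.

\begin{lemma}\label{lem:W}
The following hold for small $\tau$.
\begin{enumerate}
\item $\cO_\tau$ is the local ring of $\cX_\tau$ along a component $W$ of $X_0$. The variety $Y_0:=\psi(W)$ has function field $\kappa_0$, and its degree with respect to $\cP$ is at most $P_Y^d$.
\item Every lc center of $(\cX_\tau,\Delta_{\cX_\tau}+\cE)$ contained in $W$ dominates $Y_0$.
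\end{enumerate}
\end{lemma}

\begin{proof}
(1) The complement of $\cP+\cH$ is affine. Its coordinate ring is spanned by those $ft^{-u}$, with $f\in R_{a,b}$, that have no pole along $\cE$. So it lies in $\cO_\tau$. Finitely many $\bar f$ generate $\kappa$. Hence, for small $\tau$, the center $W$ of $\cO_\tau$ has function field $\kappa$ and is a component of $X_0$. Since $X_0$ is reduced, $\cO_{\cX_\tau,W}$ is regular with parameters $t_j$. The two local rings have the same completion and the same fraction field, so they are equal.

In large divisible degree $a$, the homogeneous coordinate ring of $Y_0$ is contained in $\bar R_{a,0}$. It contains $\bar f$ for every $\tau$-monomial $f\in R_{a,0}$. This proves the statements about $Y_0$.

(2) Choose $y_1,\dots,y_{d-e}\in K$ whose values form a basis of $\nu(K^*)$. Choose $h_1,\dots,h_e\in K$ of value zero whose residues form a transcendence basis of the residue field of $\nu|_K$. Under $h=(h_1,\dots,h_e)$, the lc places of $(X,\Theta)$ have finitely many centers on $\bA^e$. Let $h_0$ be a nonzero polynomial in the $h_j$ that vanishes on all these centers other than $\bA^e$ itself. Then $\nu(h_0)=0$.

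Write all $y_l$ and $h_j$ as ratios of finitely many $g\in R_{a,0}$. Let $G\sim_\bQ L$ be the normalized sum of the divisors $\operatorname{div}(g)+aP$. Lemma \ref{lem:ultra} gives a complement $\Theta'\geq\Delta+\frac\alpha2G$. A multiple of $\Theta-\Theta'$ is the divisor of a function $f$. Almost all $v_i$ are lc places of both complements, so $\nu(f)=0$. Take $\tau$ so small that $f$ and all the $g$ are $\tau$-monomial. Then all $E_j$ are lc places of $\Theta'$, so $(\cX_\tau,\Theta'_{\cX_\tau}+\cE)$ is lc.

Let $C\subset W$ be an lc center as in the statement. By the last sentence, none of the sections $gt^{-\nu(g)}$ of $a\cP$ vanishes on $C$. So the functions $h_j$ and $y_lt^{-\nu(y_l)}$ are units at the generic point of $\psi(C)$.

An lc place with center $C$ is also an lc place of $(X\times\bA^k,\Theta\times\bA^k+\operatorname{div}(t_1\cdots t_k))$. Its restriction to $X$ is therefore trivial or an lc place of $(X,\Theta)$. Since $h_0$ is a unit, $h_1,\dots,h_e$ are algebraically independent on $C$. Moreover $C$ is $\bT$-invariant, the $h_j$ have weight zero, and the $y_lt^{-\nu(y_l)}$ have linearly independent weights. So these $d$ functions are algebraically independent on $\psi(C)$, and $\psi(C)=Y_0$.
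\end{proof}

Let $\bar V_b\subset\kappa$ be the $\kappa_0$-span of $\bigcup_a\bar R_{a,b}$. As noted above, $\dim_{\kappa_0}\bar V_b\leq h^0(F,bH)$. For an arbitrary valuation of higher rank this inequality can be strict. Lemma \ref{lem:W}(2) rules this out.

\begin{lemma}\label{lem:rank}
For small $\tau$ we have $\deg Y_0=P_Y^d$. For all sufficiently divisible $b$ we have $\dim_{\kappa_0}\bar V_b=h^0(F,bH)$.
\end{lemma}

\begin{proof}
Fix $\tau$ as in Lemma \ref{lem:W}, and let $a,b$ be sufficiently divisible. Let $\Sigma$ be the intersection of $W$ with the other components of $X_0$. We claim that, for \emph{every} nonzero $f\in R_{a,b}$, the form $\bar f$ is a regular section of $a\cP+b\cH$ on $W\setminus\Sigma$.

Choose an admissible $\tau'\subset\tau$ for which $f$ is $\tau'$-monomial, and pull $\cX_\tau$ back to $\bA^k_{\tau'}$. The new family is normal and has the same central fiber. Its local ring along $W$ is $\cO_{\tau'}$. The rational section $ft^{-\nu(f)}$ of $a\cP+b\cH$ can have poles only along divisors over the coordinate hyperplanes. If such a divisor passes through a point of $W\setminus\Sigma$, then it contains $W$, as one sees by cutting it with the other $k-1$ coordinates. But $ft^{-\nu(f)}$ is a unit along $W$. So it is regular near $W\setminus\Sigma$, and the claim follows.

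The components of $X_0$ are lc centers, and an intersection of lc centers is a union of lc centers \cite[Theorem 7.8]{K13}. So every component of $\Sigma$ dominates $Y_0$. On the normalization $\widetilde W$, the finitely many divisors over $\Sigma$ thus define valuations that are trivial on $\kappa_0$. These are bounded below on the finite-dimensional space $\bar V_b$. Hence there is a divisor $Q$ on $\widetilde W$, independent of $a$, such that
\[
\bar R_{a,b}\subset H^0(\widetilde W,a\cP+Q)\cap\bar V_b.
\]
The sheaf $\psi_*\cO(Q)\cap\bar V_b$ on $Y_0$ is coherent, of rank at most $\dim\bar V_b$. Letting $a\to\infty$ and comparing the coefficients of $a^d$, we get
\[
h^0(F,bH)\cdot P_Y^d\leq\dim\bar V_b\cdot\deg Y_0.
\]
Each factor on the right is at most the corresponding factor on the left, so equality holds for both.
\end{proof}

\begin{lemma}\label{lem:volume}
For every $\epsilon>0$ there is a cone $\tau$ as in Lemma \ref{lem:W} such that $\cL_\beta^n\cdot W>(1-\epsilon)L_\beta^n$ for all small $\beta$.
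\end{lemma}

\begin{proof}
Consider the graded $\kappa_0$-algebra $\bigoplus\bar V_b$, with $b$ sufficiently divisible. By Lemma \ref{lem:rank} its volume is $(H|_F)^r$. It has finitely generated subalgebras of nearly the same volume, by the following argument of Cutkosky \cite{Cut}.

Take a valuation $\omega\colon\kappa^*\to\bZ^r$ given by a flag at a smooth closed point of a model of $\kappa/\kappa_0$. For $j$ at most the degree of that point, let $\Gamma^j$ be the set of pairs $(b,u)$ such that the graded piece of $\bar V_b$ of value $u$ has dimension at least $j$. Each nonempty $\Gamma^j$ is a semigroup of rank $r+1$, and $\dim\bar V_b=\sum_j\#\Gamma^j_b$. The growth coefficient of such a semigroup is the normalized volume of its Newton--Okounkov set, and so is approximated by those of its finitely generated subsemigroups \cite{KK}. Each of these is realized in a finitely generated subalgebra.

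So finitely many forms $\bar f$, with $f\in R_{a,b}$, generate a subalgebra of volume greater than $(1-\epsilon)(H|_F)^r$. For small $\tau$ these $f$ are $\tau$-monomial. Their initial forms are then sections of $a\cP+b\cH$ on all of $\widetilde W$. As $\cH$ is $\psi$-ample and $\deg Y_0=P_Y^d$, we obtain
\[
\cP^d\cdot\cH^r\cdot W>(1-\epsilon)P^d\cdot H^r.
\]
Up to a common positive factor, these are the leading coefficients of the two sides of the required inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compact}}

Apply Lemma \ref{lem:volume} with $\epsilon=\alpha^n$, and specialize $\cX_\tau$ and $W$. For almost all $i$ we get a family $\cX^{(i)}\to\bA^k$ over $\bC$ as in Lemma \ref{lem:family}. There is $\beta_*\in(0,\gamma]$, independent of $i$, such that $\cL_\beta$ is ample and the inequality of Lemma \ref{lem:volume} holds for $0<\beta\le\beta_*$. We may assume that $\beta_i\leq\beta_*$ and $\xi_i=\sum n_{ij}\rho_j$ with $n_{ij}>0$.

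Pull $\cX^{(i)}$ back by $\lambda\mapsto(\lambda^{n_{i1}},\dots,\lambda^{n_{ik}})$. This gives a normal test configuration with reduced central fiber. By the description of $\cO_\tau$, its component $W$ induces $v_i$. By (P3) and Lemma \ref{lem:rigid}, it is the special test configuration of $(X,\Delta_{\beta_i})$ given by $v_i$.

Thus the central fiber of $\cX^{(i)}$ is klt for $\beta=\beta_i$. It is lc for $\beta=0$, so it is klt for all $0<\beta\leq\beta_*$. By the torus action, the same holds for every fiber. Hence each $\xi\in\tau\cap\bZ^k$ gives a special degeneration. For $\xi=\rho_j$ its valuation is the specialization of $\ord_{E_j}$.

The log discrepancy $A_\beta$ is linear on $\tau$. The Futaki invariant $A_\beta-S_\beta$ is also linear in $\xi$, since it is a weight of the $\bT$-equivariant CM line bundle on $\bA^k$. Their values at $\rho_j$ are given by finitely many discrepancies and intersection numbers, so they are the same for almost all $i$. We may therefore take the $E_j$ from any one of these specializations. \qed

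\section{The criterion}

\subsection{K-semistable reductions}

In this subsection the base and the generic fiber are K-semistable. We call a $\bZ$-valued valuation $w$ of $K$ \emph{critical} if it is trivial, or if it is divisorial and $A_{Y,B+M}(w)=S_{Y,B+M}(w)$. Let $\cO_w\subset K(\lambda)$ be the ring of its Gauss extension $\sum f_j\lambda^j\mapsto\min(w(f_j)+j)$.

\begin{definition}\label{def:red}
A K-semistable reduction along $w$ is an extension of $F\otimes_KK(\lambda)$ to a family $\mathcal F$ over $\cO_w$ such that $(\mathcal F,\Delta_{\beta,\mathcal F})$ is a $\bQ$-Gorenstein family of K-semistable log Fano pairs for all small $\beta$. We also require that the valuation defined by the special fiber $F_0$ is invariant under scaling of $\lambda$.
\end{definition}

Let $\cX$ be a special degeneration with valuation $v$, and put $w=v|_K$. The local ring of $\cY$ along its central fiber is $\cO_w$. The special fiber of $\cX$ over this ring is the generic fiber of the triple $X_0$. So if that fiber is K-semistable, $\cX$ restricts to a K-semistable reduction along $w$. Conversely, we have the following.

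\begin{proposition}\label{prop:red}
Let $w$ be critical.
\begin{enumerate}
\item Every K-semistable reduction along $w$ extends to a unique special degeneration, and this has $c_0=0$.
\item There is a K-semistable reduction along some positive multiple of $w$. If a reduction along $w$ has K-stable special fiber, then it is the only one.
\item All K-semistable reductions along $w$ have the same $c_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The valuation $\ord_{F_0}$ is the Gauss extension of a valuation $v$ on $X$ with $v|_K=w$. This gives uniqueness, and we may assume that $v$ is nontrivial, hence divisorial. The pair $(\mathcal F,\Delta_{\mathcal F}+F_0)$ is lc by inversion of adjunction. The crepant transform of $(X\times\bA^1,\Delta\times\bA^1+X\times0)$ on $\mathcal F$ has boundary $\Delta_{\mathcal F}+(1-A_0(v))F_0$. So $A_0(v')\geq A_0(v)$ for every trivial or divisorial $v'$ over $w$. As $w$ is critical, $A_0(v)=S_0(v)$.

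Let $0\le G\sim_\bQ L_Y$. We claim that $v$ is an lc place of a complement containing $\Delta+\frac1{d+2}\phi^*G$. This is clear if $d=0$. Otherwise we follow \cite[Lemma 3.1]{LXZ}. Take an $m$-basis type divisor $\Gamma_m$ of $L_Y$ compatible with $w$ and with $G$ \cite[Lemma 3.1]{AZ}. Then $w(\Gamma_m)\to S_0(v)$ and $\Gamma_m\geq(\frac1{d+1}-o(1))G$. For each $\epsilon>0$ and large $m$, every divisorial $v'$ has $v'(\phi^*\Gamma_m)\leq(1+\epsilon)S_0(v')$ \cite[Corollary 3.6]{BJ}. So $(X,\Delta+\frac1{1+\epsilon}\phi^*\Gamma_m)$ is lc. Adding a general divisor gives complements containing $\Delta+\frac1{d+2}\phi^*G$ for which $v$ has arbitrarily small log discrepancy. The claim follows from (P4).

By Lemma \ref{lem:family}, $v$ comes from a degeneration $\cX$. It has $c_0=0$ by \eqref{eq:fut} and Lemma \ref{lem:limit}(2). Over $\cO_w$ it agrees with $\mathcal F$ in codimension one. Since $\cD$ is relatively ample on both, they are isomorphic there.

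If $\cX$ is not special, then $(\cX,\Delta_{\beta,\cX}+X_0)$ has an lc center $C\subsetneq X_0$. As $F_0$ is klt, $\psi(C)$ is a proper $\bG_m$-invariant subvariety of the central fiber of $\cY$. So $C$ lies in the closure of $\phi^*G\times\bG_m$ for some $G$ as above. This contradicts the claim and the log canonicity in Lemma \ref{lem:family}.

(2) We may assume that $w$ is nontrivial. Fix a small $\beta$. By (P6), the moduli point of $F$ extends over the valuation ring of $w$ in $K$. By the valuative criterion of \cite{BIS}, a map from a discrete valuation ring to a good moduli space, together with a lift of its generic point to the stack, lifts over some $e$-th root stack of the ring. Pulling the resulting family back to $\cO_{ew}$ gives an invariant K-semistable family for this $\beta$. Its special fiber is integral, so $K_{\mathcal F}+\Delta_{\mathcal F}\sim_\bQ0$. The pair $(F_0,\Delta_{F_0})$ is lc by \cite[Theorem 1.7]{Bir}, provided that $\beta$ is small in terms of $n$ and the coefficients of $D$. By \eqref{eq:fiber} the family is K-semistable for all smaller $\beta$. The uniqueness is in (P6).

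(3) The degenerations $\cX$ and $\cX'$ given by two reductions have the same $\overline\cY$. Since $A_0(v)=A_0(v')$, the classes $\overline\cL$ and $\overline\cL'$ are pulled back from the same class $\overline\cL_Y$. Hence
\[
c_1-c_1'=\overline\cL_Y^{\,d}\cdot\big(\psi'_*(\overline\cD')^{r+1}-\psi_*\overline\cD^{\,r+1}\big).
\]
The bracket is a multiple of the central fiber of $\overline\cY$. Its coefficient can be computed over $\cO_w$, where it is $\beta^{-r-1}$ times the difference of the two CM line bundles. Both bundles are pulled back by the same map to the moduli space, so the difference is zero.
\end{proof}

\subsection{Proof of the main results}

\begin{theorem}\label{thm:general}
For every triple $(X,\Delta,D)$ there is $\beta_0>0$ such that the following hold for each rational $\beta\in(0,\beta_0)$.
\begin{enumerate}
\item $(X,\Delta_\beta)$ is K-semistable if and only if the base and the generic fiber are K-semistable and $c\geq0$ for every K-semistable reduction along a critical valuation.
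\item $(X,\Delta_\beta)$ is K-polystable if and only if, in addition, $c=0$ occurs only for product degenerations.
\end{enumerate}
\end{theorem}

\begin{proof}
If one of the conditions fails, then the corresponding stability fails for all small $\beta$. This follows from Lemma \ref{lem:limit}(3), Proposition \ref{prop:red}(1) and \eqref{eq:fut}. It remains to show that the conditions give stability for all small $\beta$.

(1) Suppose that $\delta_{\beta_i}<1$ for a sequence $\beta_i\to0$. Choose minimizers $v_i$ and apply Proposition \ref{prop:compact}. In
\[
\sum_jn_{ij}\big(A_{\beta_i}(E_j)-\delta_{\beta_i}S_{\beta_i}(E_j)\big)=0
\]
every term is nonnegative. So the single divisor $E=E_1$ computes $\delta_{\beta_i}$ for all large $i$. Let $\cX$ be its special degeneration.

By Lemma \ref{lem:limit}(2), $\liminf A_\beta(E)/S_\beta(E)\geq1$. Here we use K-semistability of the base if $\ord_E|_K$ is nontrivial, and that of $F$ otherwise. Thus $\delta_{\beta_i}\to1$ and $A_0(E)=S_0(E)$, so $\ord_E|_K$ is critical. By (P3), the central fiber of $\cX$ has the same invariants $\delta_{\beta_i}$. Lemma \ref{lem:limit}(3), applied to that triple, shows that its generic fiber is K-semistable. So $\cX$ comes from a K-semistable reduction. Its Futaki invariant is negative at each $\beta_i$, hence $c<0$. This is a contradiction.

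(2) By (1), the pair is K-semistable for all small $\beta$. Suppose that it is not K-polystable along a sequence $\beta_i\to0$. Then there are divisors $v_i$ computing $\delta_{\beta_i}=1$ whose test configurations are not products. Apply Proposition \ref{prop:compact}. As before, each rational function $A_\beta(E_j)-S_\beta(E_j)$ vanishes at infinitely many $\beta_i$, so it vanishes identically.

Fix a large $i$. Then $A_\beta(v_i)=S_\beta(v_i)$ for all small $\beta$. As in (1), the special degeneration of $v_i$ comes from a K-semistable reduction along a critical valuation. It has $c=0$ and is not a product, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:general} and (P1). K-semistability of the base forces $r\geq1$, that is, $(K_X+D)^n=0$. Two of the other conditions are automatic.

First, $F$ is K-semistable. If $r=1$, it is geometrically $\bP^1$ with two points of equal weight. If $r\geq2$, then $D|_F$ is smooth and geometrically irreducible. For small $\beta$, a divisor computing $\delta\leq1$ on the geometric fiber would be $D|_F$ itself, by (P3) and (P4). That divisor has $A/S=r+1$, so $F$ is K-stable.

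Second, a nontrivial reduction along the trivial valuation has $A_0(v)=0$, so $v$ is a multiple of $\ord_D$. Then $A_\beta(v)/S_\beta(v)\to r+1$ by Lemma \ref{lem:limit}(2), and $c>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curve}]
We have $S_{Y,B+M}(\ord_p)=\ell/2$, so the points in question give the nontrivial critical valuations. Take a reduction along $e\ord_p$, and let $y$ be an affine coordinate on $Y$ vanishing at $p$. For general $a\in\bC$, the closure $\Sigma\subset\overline\cY$ of $\{y=a\lambda^e\}$ is a section with $\Sigma^2=e$, and $\psi^{-1}(\Sigma)$ is a model $X'$ as in the statement. Let $Y_0$ be the central fiber of $\overline\cY$. Since $c_0=0$, we have $\overline\cL_Y\equiv\ell(\Sigma-\frac e2Y_0)$. Therefore
\begin{equation}\label{eq:curve}
c_1=\ell\Big(\frac e2D^n-D'^n\Big).
\end{equation}
The ratio $D'^n/e$ does not depend on the choice of $X'$, by the proof of Proposition \ref{prop:red}(3) over a common cover. Now apply Theorem \ref{thm:main}.
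\end{proof}

\section{Examples, counterexamples and further discussion}\label{sec:ex}

\subsection{Surfaces}

The surfaces of \cite{FLSZZ} are blow-ups of $\bP^1\times\bP^1$ at $m$ points of a smooth curve of bi-degree $(1,2)$, and $D$ is the proper transform of that curve. Here $\ell=1$ and $D^2=4-m$. The critical points are the two branch points of $D\to\bP^1$. A double base change gives $D'^2=6-2m$ if the ramification point has been blown up, and $D'^2=4-2m$ otherwise. By \eqref{eq:curve}, $c_1=m-2$ and $c_1=m$ respectively. This recovers the K-unstable example of \cite{FLSZZ}, and the existence of KEE metrics in all the cases that were left open there and settled in \cite{F19b}.

\subsection{Pencils of plane cubics}

Take coordinates $([s:t],[x:y:z])$ on $\bP^1\times\bP^2$, and let $q(x,y,z)$ be a general quadratic form. The surface
\[
\overline D=\{s\,x^2y+t\,zq=0\}
\]
contains the curves
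\[
C_0=\{t=x=0\},\qquad C_1=\{s=z=0\},\qquad C_2=\{s=q=0\}.
\]
Let $X^0$ be the blow-up of $C_0$. For $e=1,2$, let $X^e$ be the blow-up of $C_0$ and $C_e$. In each case let $D$ be the proper transform of $\overline D$.

\begin{proposition}\label{prop:3fold}
The pairs $(X^e,D)$ are smooth and asymptotically log Fano. They have the same surface $D$, the same general fiber and the same K-semistable base. For small $\beta$, only $(X^2,(1-\beta)D)$ admits a KEE metric.
\end{proposition}

\begin{proof}
The only singularities of $\overline D$ are three nodes on $C_0$, and the first blow-up resolves them. The second blow-up does not change $D$. The divisor $-(K_{X^e}+D)$ is a fiber of the projection $\phi$ to $\bP^1$. The centers are cut out in their planes by forms of degree at most $2$, so $D$ is $\phi$-ample.

All fibers of $\phi$ are reduced with normal crossings. The fiber of $D$ over $t=0$ has type $I_0^*$, with lct equal to $\frac12$. Its other fibers are reduced plane cubics, with lct at least $\frac23$. By inversion of adjunction these are also the thresholds for $(X^e,D)$. So the base is K-semistable, and $t=0$ is its only critical point.

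Substituting $t/s=\lambda^2t'$ and $x=\lambda x'$ gives the family of plane cubics
\[
x'^2y+t'z\,q(\lambda x',y,z)=0.
\]
Its special fiber is smooth. So it is a K-stable reduction along $2\ord_{t=0}$, as in the proof of Theorem \ref{thm:main}, and it is the only one up to base change. Its valuation $v$ is monomial, with $v(x)=1$ and $v(t)=2$. One has $A_\beta(v)=1+\beta$.

The sections of multiples of $L_\beta$ are forms of normalized bi-degree $(1+\beta,3\beta)$ that vanish to order $\beta$ along the centers. Since $v(q)=0$, replacing $q$ by $z^2$ in the ideal of $C_2$ does not change the distribution of their values. Let $i,k,\tau,\sigma$ be the normalized exponents of $x,z,t,s$, so that $\sigma+\tau=1+\beta$. They range over the prism
\[
\Pi=\{i,k\geq0,\ i+k\leq3\beta,\ 0\leq\tau\leq1+\beta\}
\]
with the corner $\Pi_0=\{i+\tau<\beta\}$ removed. For $e=1,2$, the corner $\Pi_e=\{k/e+\sigma<\beta\}$ is also removed. The value of $v$ on a monomial section is $i+2\tau-\beta$. So $A_\beta(v)-S_\beta(v)$ is the mean of $g=1+2\beta-i-2\tau$ over this region, whose volume is $L_\beta^3/6$. We have $\int_\Pi g=0$ and
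\[
\int_{\Pi_0}g=\tfrac43\beta^3+\tfrac43\beta^4,\quad
\int_{\Pi_1}g=-\tfrac43\beta^3-\tfrac78\beta^4,\quad
\int_{\Pi_2}g=-\tfrac73\beta^3-\tfrac76\beta^4.
\]
By \eqref{eq:fut}, the integral of $g$ over the region equals $(4c_1\beta^3+c_2\beta^4)/24$. This gives Table \ref{tab}, and Theorem \ref{thm:main} finishes the proof.
\end{proof}

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
threefold & $D^3$ & $(c_1,c_2)$ & small cone angles\\
\midrule
$X^0$ & $19$ & $(-8,-32)$ & K-unstable\\
$X^1$ & $11$ & $(0,-11)$ & K-unstable\\
$X^2$ & $5$ & $(6,-4)$ & KEE metrics exist\\
\bottomrule\\
\end{tabular}
\caption{K-stability of $(X^e,(1-\beta)D)$}\label{tab}
\end{table}

\begin{remark}
By Proposition \ref{prop:3fold}, no condition on the variety $D$, the base and the general fiber alone can replace (3) in Theorem \ref{thm:main}. The threefold $X^1$ shows that the last coefficient $c_{d+1}$ cannot be dropped from Theorem \ref{thm:general}(1).
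\end{remark}

\end{document}
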